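\documentclass[showpacs,amsmath,amssymb,10pt]{revtex4}
\newcommand{\D}{{\cal D}}
\newcommand{\G}{{\cal G}}
\newcommand{\Res}{{\cal R}}
\newcommand{\Cb}{\bar C}
\begin{document}

\title{Role of initial velocities in spherical collapse with a fixed equation of state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spherical collapse of a perfect fluid whose equation of state and initial density are both prescribed, so that only the initial velocity is free. It is shown that, for every causal and genuinely nonlinear barotropic equation of state and any smooth initial data, an arbitrarily small $C^1$ change of the velocity produces a naked curvature singularity, with no shock or trapped surface in its past. The new velocity is smooth except on one sphere. If the original data describe a static star, the singularity is visible from infinity. For $p=k\rho$ with $0<k<1$, another velocity takes the same density profile to a black hole.
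\end{abstract}

\pacs{04.20.Dw, 04.40.Dg, 04.70.Bw}
\maketitle

A cloud that collapses under its own weight may end as a black hole (BH), or it may develop a naked singularity (NS) from which light escapes. For dust the outcome can be read off from the initial density and velocity \cite{dust}. For general type I matter, Joshi and Dwivedi \cite{JD} and Joshi and Goswami \cite{JG} found that any regular density and pressure profiles can be evolved to either end state. Their constructions choose functions of time along with the initial velocity, and compute the pressures afterwards. As noted in \cite{JG}, the resulting equation of state may then depend explicitly on time.

The question is whether this freedom of outcome survives once the equation of state is fixed. For $p=k\rho$ this was argued in \cite{GJ}. That argument, like the related one in \cite{GGMP}, assumes that certain functions stay differentiable up to the singularity, and does not derive this from the initial value problem. The rigorous NS solutions of Guo, Had\v zi\'c and Jang, found numerically by Ori and Piran, need small $k$ and a particular self-similar profile \cite{GHJ}. Trapped surfaces are known to form from special classes of fluid data \cite{trap}. Yang \cite{Yang} has recently recorded that it is not known whether arbitrarily small perturbations of a spherical star in equilibrium can produce a visible singularity. We show here that the velocity alone can produce a NS from every smooth density profile, for a general equation of state, and that the velocities which do so are dense in $C^1$. For $p=k\rho$ we also obtain a BH from every profile.

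Our method is as follows. A spherical compression wave steepens as it travels inwards, and obeys Burgers' equation with $\ln R$ as the time \cite{John}. A thin pulse of very small slope can therefore be shaped so that it reaches the center unbroken and raises the density there by a definite amount. We prove that this amount depends only on the central density already reached. A thinner pulse is then placed inside the first, and so on. The slopes are summable while the gains in density are not. The estimates adapt the geometric optics of focusing pulses \cite{CR}. Without gravity, shock-free blowup by focusing is known for self-similar flows \cite{impl}, and acoustic focusing has been used to obtain norm inflation \cite{infl}. For the BH we use the opposite regime of very fast infall, where the equations have exact Riemann invariants.

In comoving coordinates, and in units where $8\pi G$ and the speed of light are one, the metric is
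\begin{equation}
ds^2=-e^{2\nu}dt^2+e^{2\psi}dr^2+R^2d\Omega^2 .
\end{equation}
The pressure $p(\rho)$ is smooth for $\rho>0$, and we assume
\begin{equation}
0<p<\rho,\qquad 0<c^2\equiv\frac{dp}{d\rho}<1,\qquad
\G\equiv1-c^2+\frac{\rho+p}{2c^2}\frac{d^2p}{d\rho^2}>0 .
\label{eos}
\end{equation}
The dominant and strong energy conditions then hold. The last inequality is the condition of genuine nonlinearity, and is true whenever $p(\rho)$ is convex. So (\ref{eos}) covers $p=k\rho$ with $0<k<1$, and all polytropes with adiabatic index in $(1,2]$.

Put $D=e^{-\nu}\partial_t$, $U=DR$ and $\Gamma=e^{-\psi}R'$, and let $F$ be the mass function. The Einstein equations are \cite{MS,JG}
\begin{equation}
F'=\rho R^2R',\quad DF=-pR^2U,\quad \nu'=-\frac{p'}{\rho+p},\quad
D\Gamma=U\Gamma\frac{\nu'}{R'},\quad \Gamma^2-U^2=1-\frac FR .
\label{ein}
\end{equation}
The third one lets us set $\nu=-w$, where $w(\rho)=\int dp/(\rho+p)$. We keep the comoving time but use $R$ as the radial coordinate, as in \cite{LL}. Then $D=e^w\partial_t+U\partial_R$ and
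\begin{equation}
ds^2=-e^{-2w}dt^2+\Gamma^{-2}(dR-e^{-w}Udt)^2+R^2d\Omega^2 .
\label{metric}
\end{equation}
Regard $U$ and $q=F/R^2$ as radial vector fields on $\mathbb R^3$, with $R=|x|$. Equations (\ref{ein}) become
\begin{equation}
\begin{split}
&e^ww_t+U\cdot\nabla w+c^2\,{\rm div}\,U=0,\\
&e^wU_t+U\cdot\nabla U+\Gamma^2\nabla w+\tfrac12(q+px)=0,\\
&e^wq_t+(\rho+p)U=0,\qquad \Gamma^2=1+|U|^2-x\cdot q ,
\end{split}
\label{sys}
\end{equation}
with the constraint ${\rm div}\,q=\rho$. The first equation says that $\rho_t+{\rm div}[e^{-w}(\rho+p)U]=0$, so the constraint propagates. Conversely, a radial solution of (\ref{sys}) that obeys the constraint gives back (\ref{ein}).

The system for $Z=(w,U,q)$ has smooth coefficients, also at the center. It is symmetric hyperbolic, with symmetrizer ${\cal S}={\rm diag}(c^{-2},\Gamma^{-2},1)$. The radial sound speeds $\lambda_\pm$ and the speed $\mu$ of outgoing light are
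\begin{equation}
\lambda_\pm=e^{-w}(U\pm c\Gamma),\qquad \mu=e^{-w}(U+\Gamma),
\end{equation}
and the other characteristic speeds are $0$ and $e^{-w}U$. We use the standard theory of such systems \cite{Majda}, in regions through whose future boundary all characteristics leave. Smooth solutions exist locally and depend continuously on data and parameters. They continue as long as they are bounded in $C^1$ and stay in a compact set of states. Solutions of class $C^1$ are unique and have finite propagation speed.

The initial data at $t=0$ are the density $\rho_0(R)$ and the velocity $U_0(R)$. Smoothness always refers to functions and vector fields on $\mathbb R^3$. We assume that $\rho_0(0)>0$, and that $F_0=\int_0^R\rho_0R^2dR<R$ for $R>0$. Then every velocity profile is allowed, and none gives an initially trapped sphere. We prove the following two statements.

(A) {\it Assume (\ref{eos}), let $(\rho_0,U_0)$ be smooth near the center, and let $\epsilon>0$. There is a velocity $\tilde U_0$ with $\|\tilde U_0-U_0\|_{C^1}<\epsilon$, the difference being supported in $0<R<\epsilon$ and smooth except on one sphere, for which the following holds. There is a region
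\begin{equation}
\Omega=\{0\le R\le R_1,\ 0\le t\le T(R)\},\qquad O=(t_*,0),\quad t_*=T(0)>0,
\label{Om}
\end{equation}
of diameter less than $\epsilon$, such that the solution with data $(\rho_0,\tilde U_0)$ is $C^1$ and has no trapped spheres in $\Omega\setminus\{O\}$. The density tends to infinity as $O$ is approached. An outgoing radial null geodesic starts at $O$ and reaches $R=R_1$. Near $R=R_1$ the solution coincides with the one having data $(\rho_0,U_0)$.}

(B) {\it Let $p=k\rho$ with $0<k<1$, and let $\rho_0$ be smooth near the center. There are a smooth initial velocity $U_0\le0$ and a radius $R_a>0$ such that the outgoing light cone of the initial sphere $R=R_a$ contains a trapped sphere. The solution is smooth in the causal past of that sphere. The same is true for all sufficiently close smooth spherical data.}

We begin with (A). Let $Z_0$ be the smooth solution with data $(\rho_0,U_0)$ near the initial center. For fixed $t_*$ and $R_\sharp<R_1$, call a pair $(Z,T)$ {\it admissible} if $T$ is smooth with $T(0)=t_*$, $Z$ is a smooth radial solution near $\Omega$ with initial density $\rho_0$, and:

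(i) $\lambda_-<0<\lambda_+$ in $\Omega$, and $\lambda_+<1/T'<\mu$ on the top boundary $t=T(R)$;

(ii) $1/T'(0)=e^{-w}(1+c)/2$ at $O$;

(iii) the ingoing sound ray that ends at $O$ starts from a radius $R_f<R_\sharp$, and the initial velocity equals $U_0$ for $R\ge R_\sharp$.

The top boundary thus moves faster than sound and slower than light. Condition (i) also gives $|U|<\Gamma$, that is $F<R$. For small $t_*$ the speeds of $Z_0$ are nearly constant on a region of size $O(t_*)$. We may therefore take $T_0$ linear, and $R_\sharp$, $R_1$ fixed multiples of $t_*$, so that $(Z_0,T_0)$ is admissible and the outgoing sound ray from $(0,R_\sharp)$ meets the top before $R_1$. We shall change $T$ only very near $O$. By finite propagation, all our admissible solutions then equal $Z_0$ near $R=R_1$. The main step is this.

(C) {\it For each compact interval $I\subset(0,\infty)$ there is $d_I>0$ with the following property. If $(\bar Z,T)$ is admissible and $\bar\rho(O)\in I$, then for all small $\sigma>0$ there is a smooth radial solution $Z$ near $\Omega$, with initial density $\rho_0$, which satisfies (i), (iii) and
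\begin{equation}
\rho(O)\ge\bar\rho(O)+d_I,\qquad |\ln(\rho/\bar\rho)|\le1\ \ \mbox{in }\Omega .
\label{gain}
\end{equation}
As $\sigma\to0$, $Z\to\bar Z$ in $C^1$ on compact subsets of $\Omega\setminus\{O\}$. The change in $R_f$ tends to zero, and the support of the change in initial velocity shrinks to the sphere $R=R_f$.}

To prove (C) we use a small amplitude $\delta$, which will depend only on $I$. Constants $C$ depend only on the equation of state and $I$. Constants $\Cb$ may also depend on $(\bar Z,T)$. Neither depends on $\delta$ or $\sigma$. A star marks background values at $O$, and $\lambda_*=e^{-w_*}c_*$. Put
\begin{equation}
s=(t-t_*)/\sigma,\qquad y=x/\sigma,\qquad Y=(1+|y|^2)^{1/2}.
\end{equation}
We solve in $\Omega_\sigma=\{R\le R_1,\ 0\le t\le T(\sigma Y)+\sigma\}$, which contains $\Omega$ and a neighborhood of $O$.

We call $R\le\eta$ the {\it near zone} and $R\ge\eta$ the {\it far zone}. Here $\eta$ depends on $(\bar Z,T)$. It is so small that, within distance $C\eta$ of $O$, the smooth coefficients below are as close as needed to their values at $O$. A $y$ or $s$ derivative of such a coefficient is $O(\Cb\sigma)$, and we also take $\eta$ small enough that this is at most $1/Y$ in the near zone. In the far zone $Y$ is comparable with $1/\sigma$.

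First we choose the shape of the pulse. Let $g(\xi)$ be $0$ for $\xi\le-1$ and $1$ for $\xi\ge1$, with $g'$ proportional to $\exp[-1/(1-\xi^2)]$ in between. Let $h$ be smooth with compact support, with $h=1$ on $[-1,1]$ and $\int_0^\infty h=0$. For $S\ge1$ put
\begin{equation}
f(\xi)=\delta\,g(\xi)\,h(\xi/S).
\end{equation}
Then $\int f=0$. For small $\delta$ and $0\le L\le2S$ we have $J\equiv1+Lf'\ge1/2$, so that
\begin{equation}
b\bigl(L,\xi+Lf(\xi)\bigr)=f(\xi),\qquad W(L,\theta)=\int_{-\infty}^\theta b(L,\theta')\,d\theta'
\end{equation}
define smooth functions. They obey $b_L=-bb_\theta$ and $W_L=-b^2/2$. Since $\int b\,d\theta=\int fJ\,d\xi=0$, both vanish outside $-1\le\theta\le CS$. On this interval, for each fixed $m\ge1$,
\begin{equation}
|b|+|\partial_\theta^mb|\le C\delta,\quad |W|\le C\delta(2+\theta),\quad
(2+\theta)|\partial_\theta^mb|\le C\delta(1+L),\quad |b_\theta|\le\frac1L .
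\label{prof}
\end{equation}
Indeed $b_\theta=f'/J$. For $m\ge2$, $\partial_\theta^mb$ is a linear combination of terms $L^{j-1}f^{(m_1)}\cdots f^{(m_j)}J^{-m-j}$ with all $m_i\ge2$. For $|\xi|\le1$ we have $|g^{(m_i)}|\le C(g')^{1-1/j}$, so such a term is at most $C\delta(Lf')^{j-1}J^{-m-j}\le C\delta$, while $\theta\le1+L$. For $\xi\ge1$ we have $|f^{(m)}|\le C\delta S^{-m}$, so $|\partial_\theta^mb|\le C\delta/S$. This gives (\ref{prof}). The last bound in (\ref{prof}) is what will make the initial slope small.

Next we place this profile on the background. In radial components (\ref{sys}) reads $Z_t+AZ_R+B=0$, where $A$ has right and left eigenvectors
\begin{equation}
e_\pm=(c,\pm\Gamma,0),\qquad l_\pm=\tfrac12(c^{-1},\pm\Gamma^{-1},0)
\end{equation}
for the eigenvalues $\lambda_\pm$. For $Z=\bar Z+z$ the left side equals
\begin{equation}
\D z+Q(z)z_R+O(|z|^2)\bigl(|z_R|+R^{-1}\bigr),\qquad
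\D=\partial_t+\bar A\partial_R+\frac{2N}{R}+M .
\label{exp}
\end{equation}
Here $Q(z)=z\cdot\nabla_ZA$ and $Nz=(e^{-\bar w}\bar c^2z_U,0,0)$. The matrix $M$ is smooth, because $\bar U/R$ is. The last term in (\ref{exp}) is a Taylor remainder with smooth coefficients and may be differentiated. In constructing the pulse, we evaluate eigenvalues and eigenvectors on $\bar Z$.

Let the phase $a$ solve $a_t+\lambda_-a_R=0$ with $a(t,0)=t-t_*$. We work near the ray $a=0$, where $a_R>0$. Put $u=\alpha e_-/R$ and require $l_-\cdot\D u=0$. Since
\begin{equation}
-\lambda_\pm+2\,l_\pm\cdot Ne_\pm=-e^{-\bar w}\bar U=O(R),
\end{equation}
this is a linear transport equation for $\alpha$ with smooth coefficients. We solve it with $\alpha=1$ at $R=0$. Define $\gamma=a_R\,\alpha\,e_-\cdot\nabla_Z\lambda_-$ and $\Pi=a_R(\bar A-\lambda_-)$. By (i), the range of $\Pi$ is the kernel of $l_-$. Also $l_-\cdot Q(e_-)e_-=e_-\cdot\nabla_Z\lambda_-$. Hence
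\begin{equation}
\Pi u_1=-\D u,\qquad 2\Pi u_2=\frac\gamma R\,u-a_RQ(u)u
\label{corr}
\end{equation}
have unique solutions with vanishing $w$ component, and $R^2u_1$, $R^2u_2$ are smooth. Direct evaluation at $O$ gives
\begin{equation}
Ru=(c_*,-1,0),\quad R^2u_1=(0,\lambda_*,0),\quad R^3\D u_1=0,\quad
e_-\cdot\nabla_Z\lambda_-=-e^{-w_*}\G_* .
\label{tip}
\end{equation}
The third relation holds because $(\partial_R+2/R)R^{-2}=0$.

Let $\gamma_0(R)$ be the value of $\gamma/\lambda_-$ on the ray $a=0$, continued slightly to $t<0$. By (\ref{eos}) and (\ref{tip}), $\gamma_0(0)=e^{-w_*}\G_*/\lambda_*^2>0$. We now set
\begin{equation}
S=\gamma_0(0)\ln\frac1\sigma,\qquad L(R)=\int_\sigma^R\gamma_0(r)\frac{dr}r,\qquad \theta=\frac a\sigma .
\end{equation}
For small $\sigma$ and $R\ge\sigma$ we have $0\le L\le2S$. Moreover $L\le C(1+\ln Y)$ in the near zone, and $L=S+O(1)$ wherever $R$ is bounded away from zero. The ingoing pulse is
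\begin{equation}
z^-=\sigma u\,b+\sigma^2\bigl(u_1W+u_2b^2\bigr).
\label{pulse}
\end{equation}

This pulse would change the initial density, so we add an outgoing one, $z^+$. It is given by the same formulas with $e_+,l_+,\lambda_+$ in place of $e_-,l_-,\lambda_-$, except that $L_+$ solves $(\partial_t+\lambda_+\partial_R)L_+=\gamma_+/R$. The data for $a_+,\alpha_+,L_+$ are $a,-\alpha,L$ at $t=0$. This pulse stays in the far zone, has $L_+=S+O(1)$, and leaves through the top before $R_1$. At $t=0$ the leading terms of $z^-+z^+$ add up to $\sigma\alpha b\,(0,-2\bar\Gamma,0)/R$, which is a change of velocity only.

Near the center we use instead the exact solution of the linear equations with coefficients frozen at $O$,
\begin{equation}
z^c=(c_*\phi_s,\,-\lambda_*\nabla_y\phi,\,0),\qquad
\phi=\frac{W(0,s+|y|/\lambda_*)-W(0,s-|y|/\lambda_*)}{|y|}.
\label{core}
\end{equation}
It is smooth at $y=0$, and its $w$ component at $O$ is
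\begin{equation}
z^c_w(O)=2e^{w_*}g'(0)\,\delta .
\label{lin}
\end{equation}
By (ii), $\lambda_*T'(0)<1$. So the second term of $\phi$ vanishes in $\Omega_\sigma$ for $|y|\ge K$, where $K\ge1$ depends only on $I$. For $K\le|y|\le2K$ we have $L\le C$, and (\ref{tip}) shows that $z^--z^c$ and its $(s,y)$ derivatives are bounded by $C\delta^2+\Cb\sigma$. We pass from $z^c$ to $z^-$ across this shell with a fixed cutoff, add $\bar Z+z^+$, and call the result $Z^a$.

On the support of $Z^a-\bar Z$ in the near zone we have $|s|+|\theta|\le CY$. By (\ref{prof}), $Z^a-\bar Z$ and the $(s,y)$ derivatives of $Z^a$, up to any fixed order, are therefore bounded everywhere by
\begin{equation}
C\delta/Y+\Cb\sigma .
\label{size}
\end{equation}

Let $\Res$ be $\sigma$ times the left side of the equations evaluated on $Z^a$, that is, the error in the variables $(s,y)$. Insert (\ref{pulse}) in (\ref{exp}). Since $\Pi u=0$, and by (\ref{corr}), the leading terms proportional to $b_\theta$, $b$ and $bb_\theta$ cancel, apart from $\sigma^2(\gamma/R-\lambda_-L_R)u\,bb_\theta$. The bracket here is $O(a/R)$, so this term is at most $\Cb\sigma SY^{-2}$. The only remaining term linear in the profile is $\sigma^3(\D u_1)W$, and by (\ref{tip}) it has the same bound.

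All other terms are at least quadratic in the profile and carry a factor $Y^{-3}$. In them an undifferentiated $W$ comes either with a further factor $1/Y$ or in the product $Wb_\theta$, which is controlled by the third bound in (\ref{prof}). The same estimates apply to $z^+$, and they survive differentiation in $y$. For $|y|\le2K$ the error is at most $C\delta^2+\Cb\sigma$. Writing $|\cdot|_6$ for the size of all $y$ derivatives of order at most six, we obtain
\begin{equation}
|\Res|_6\le C\delta^2\,\frac{1+\ln Y}{Y^3}\,{\bf 1}_{\rm near}+\frac{\Cb\sigma S}{Y^2}+\Cb\sigma^2\,{\bf 1}_{\rm overlap}.
\label{res}
\end{equation}
At each $y$, $\Res$ is supported in a set of $s$ of length at most $\Cb S$. The last term accounts for products of $z^-$ and $z^+$. These overlap only in a set of $(s,y)$ volume $\Cb S^2\sigma^{-2}$.

We now show that an exact solution stays close to $Z^a$. Let $Z$ have the initial $w$ and $q$ of $\bar Z$ and the initial velocity of $Z^a$. The constraint then holds. The difference $V=Z-Z^a$ is initially $O(\sigma^2S)$, with its $y$ derivatives, and is supported in a shell of $y$ volume $\Cb S\sigma^{-2}$. In Cartesian form it obeys
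\begin{equation}
V_s+A^i(Z)\partial_iV=-\Res-[A^i(Z)-A^i(Z^a)]\partial_iZ^a-\sigma[B(Z)-B(Z^a)],
\label{V}
\end{equation}
where $A^i$ and $B$ now denote the smooth coefficients of (\ref{sys}). By finite propagation $Z=\bar Z$ ahead of the ray $a=-\sigma$, so $|s|\le CY$ on the support of $V$ in the near zone. Also $V=0$ near $R=R_1$, and we extend it outwards by zero. Each slice of constant $s$ is then all of space or the exterior of a ball.

By (ii) there is $\kappa>0$, depending only on $I$, with $(T'(0)+\kappa)\lambda_*\le1-1/C$. With a constant $\Lambda$ to be chosen, put
\begin{equation}
d=\frac{T(\sigma Y)-t_*}\sigma+1-s+\kappa Y,\quad \omega^2=d^{1/2}e^{-\Lambda\sigma s},\quad
E(s)=\sum_{|\beta|\le6}\int\omega^2\,\partial^\beta V\cdot{\cal S}(Z)\partial^\beta V\,dy .
\end{equation}
We have $d\ge\kappa Y$, and $d\le CY$ on the support of $V$ in the near zone. Thus $\omega\ge Y^{1/4}/\Cb$. For small $\sigma$ we also have $\omega\ge1/C$ on the support, because $Y$ is of order $1/\sigma$ there when $\Lambda\sigma|s|\ge1$.

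Suppose that $E\le\delta^2$ up to some time. Each $|\nabla^mV|$ depends only on $s$ and $|y|$. The Sobolev inequality, in one dimension for $|y|\ge1$ and in three for $|y|\le1$, therefore gives
\begin{equation}
|\partial^\beta V|\le\frac{C\sqrt E}{\omega Y},\qquad|\beta|\le4 ,
\label{sob}
\end{equation}
with $\Cb$ in place of $C$ in the far zone. So these derivatives obey the bound (\ref{size}) too. Near $O$ the background satisfies (i) with a margin $1/C$, by (ii), while in the far zone $Z-\bar Z\to0$. Hence (i) holds for $Z$ if $\delta$ and then $\sigma$ are small.

Differentiate (\ref{V}) up to six times and form the usual energy identity. The flux through the top boundary has the favorable sign, since $T'\lambda_+<1$. Apart from the source $\Res$, there are three kinds of terms, each a multiple of $\omega^2|V|_6^2$.

(a) Differentiating $d^{1/2}$ gives a coefficient at most $-1/(CY)$ in the near zone, because the eigenvalues of $d_s+A^i\partial_id$ are at most $-1+(T'+\kappa)\lambda_+\le-1/C$ there. In the far zone the coefficient is at most $\Cb\sigma$.

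(b) The derivatives of ${\cal S}$ and $A^i$, the commutators, and the last two terms of (\ref{V}) give at most $C\delta/Y+\Cb\sigma$. Indeed each product has total order at most seven, so it contains at most one derivative of $V$ of order above four. It also contains either a factor $\sigma$ or another differentiated factor bounded by (\ref{size}).

(c) The exponential weight contributes $-\Lambda\sigma E$.

Choose $\delta$, depending only on $I$, so that (a) dominates the term $C\delta/Y$. Then choose $\Lambda$, depending on $(\bar Z,T)$, so large that the total coefficient is at most $-1/(CY)$ in both zones. The Cauchy--Schwarz inequality gives
\begin{equation}
E\le E|_{t=0}+C\iint\omega^2\,Y\,|\Res|_6^2\,dy\,ds ,
\end{equation}
again with $\Cb$ in the far zone. The initial energy is $O(\sigma^{3/2}S^3)$. The second and third terms of (\ref{res}) contribute $O(\sigma^{3/2}S^3)$ and $O(\sigma^{1/2}S^2)$. For the first term, note that $e^{-\Lambda\sigma s}$ is bounded by $\Cb$ and tends to one pointwise. By dominated convergence its contribution is at most
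\begin{equation}
C\delta^4\int_1^\infty Y^{-3/2}(1+\ln Y)^2\,dY+o(1).
\end{equation}
Hence
\begin{equation}
E\le C\delta^4+o(1)\qquad(\sigma\to0),
\label{E}
\end{equation}
where $C$ does not depend on the background. For small $\delta$ this improves the assumption $E\le\delta^2$. So $Z$ exists and is smooth throughout $\Omega_\sigma$.

We can now read off (C). By (\ref{lin}), (\ref{sob}) and (\ref{E}),
\begin{equation}
w(O)-\bar w(O)\ge2e^{w_*}g'(0)\,\delta-C\delta^2-o(1),
\end{equation}
while $|Z-\bar Z|\le C\delta+o(1)$ everywhere. This gives (\ref{gain}) for a small $\delta$ depending only on $I$.

On a compact set that avoids $O$, the perturbation is supported where $R$ is bounded away from zero. There $V$ and $\nabla_xV$ are $O(\sigma^{1/4})$ by (\ref{sob}). Also $z^\pm$ and $\partial_Rz^\pm$ are $O(|b_\theta|+\sigma S)=O(1/S)$ by (\ref{prof}). Time derivatives follow from the equations, so $Z\to\bar Z$ in $C^1$ on that set. The initial velocity changes only within $O(\sigma S)$ of $R_f$. Finally, the change of $\lambda_-$ is bounded, and tends to zero outside every neighborhood of $O$. By Gronwall's inequality the ingoing ray that ends at $O$ moves by $o(1)$. This proves (C).

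The singularity is obtained by repeating this step. Given an admissible pair $(Z_j,T_j)$, let $B_j$ be a disc about $O$ on which $|\ln(\rho_j/\rho_j(O))|\le1$, where in this paragraph and the next two $\rho_j$ denotes the density of $Z_j$. We take the discs nested, with radii tending to zero. Apply (C) with $I=[\rho_0(O),n]$, where $n$ is the least integer above $\rho_j(O)$, and call the result $Z_{j+1}$. Take $\sigma$ so small that four quantities are below a tolerance $\epsilon_j$: the $C^1$ norm of $Z_{j+1}-Z_j$ outside $B_j$, the change of $\ln\rho$ there, the change of $R_f$, and the greatest distance from $R_f$ at which the initial velocity changes.

To restore (ii), observe that both the old slope $T_j'(0)$ and the required new slope lie in the open interval $(1/\mu,1/\lambda_+)$ of $Z_{j+1}$ at $O$. We can therefore bend $T_j$ inside $B_{j+1}$, as close to $O$ as we like, keeping $T(0)=t_*$ and (i). This gives an admissible pair $(Z_{j+1},T_{j+1})$. The increasing sequence $\rho_j(O)$ tends to infinity. Otherwise only finitely many intervals $I$ would be used, and by (\ref{gain}) the increments would be bounded below.

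We let the $\epsilon_j$ decrease so fast that their sum is less than $\min(\epsilon,1)$, the radii $R_f$ have a positive limit, and the strict inequalities (i) persist outside each $B_j$. Then $T_j$ is eventually constant near each $R>0$, and its limit $T$ is continuous at $R=0$. The solutions converge in $C^1$ on compact subsets of the limiting region $\Omega\setminus\{O\}$. The limit solves (\ref{sys}) and has $F<R$ and initial density $\rho_0$. Its initial velocity is as stated in (A), since the supports of the changes accumulate at only one radius. On $\Omega\cap(B_j\setminus B_{j+1})$ we have
\begin{equation}
|\ln(\rho/\rho_j(O))|\le2+\sum_{i>j}\epsilon_i\le3 .
\end{equation}
Therefore $\rho\to\infty$ along every approach to $O$.

The invariant $R_{ab}R^{ab}=\rho^2+3p^2$ thus diverges at $O$. The central observer arrives there in the finite proper time $\int_0^{t_*}e^{-w}dt$. If we write $R=rv$ as in \cite{JG}, then $D\rho=-3(\rho+p)Dv/v$ at the center, so that $v\to0$. Hence $O$ is a central shell-focusing singularity in the sense of that paper.

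To see that it is naked, consider the outgoing radial null geodesics, which obey
\begin{equation}
\frac{dt}{dR}=\frac1\mu .
\label{null}
\end{equation}
Let $t(R;t_0)$ be the one that leaves the regular center at $t_0<t_*$. It cannot reach the top boundary, where $T'>1/\mu$. So it extends to $R=R_1$, with $t_0\le t(R;t_0)<T(R)$. As $t_0\uparrow t_*$ these curves increase to a solution $t^*(R)$ of (\ref{null}) on $(0,R_1]$, and
\begin{equation}
t_*\le t^*(R)\le T(R).
\end{equation}
Thus $t^*(R)\to t_*$ as $R\to0$, and this geodesic emerges from $O$. Every event before it has a compact causal past that avoids $O$, so there the solution is the unique $C^1$ evolution of the data. This completes the proof of (A).

We turn to (B), where $c=\sqrt k$ is constant. Choose radii
\begin{equation}
0<R_0<R_a<F_0(R_b)<R_b<R_2
\end{equation}
with $\rho_0$ smooth and positive on $[0,R_2]$. On $[R_0,R_2]$ take $U_0=-He^{-R/\ell}$, and cut it off smoothly outside. We first choose $\ell$ small and then $H$ large. Away from the center we may evolve $F$ by $DF=-pR^2U$. The constraint still propagates, since ${\cal C}=F_R-\rho R^2$ obeys ${\cal C}_t+(e^{-w}U{\cal C})_R=0$.

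Put $U=-He^\chi$ and $\tau=Ht$. The equations for $(w,\chi,F)$ form a symmetric hyperbolic system that depends smoothly on $H^{-2}$. At $H^{-2}=0$ the mass function decouples, and with $D_0=e^w\partial_\tau-e^\chi\partial_R$ we have
\begin{equation}
D_0w=c^2e^\chi(\chi_R+2/R),\qquad D_0\chi=e^\chi w_R .
\label{lim}
\end{equation}
By the second equation, $d\zeta=\frac12e^{-2\chi}dR+e^{-w-\chi}d\tau$ is a closed form. In this limit outgoing light rays have constant $R$, ingoing ones have constant $\zeta$, and fluid shells obey $d\zeta/dR=-\frac12e^{-2\chi}$. In the coordinates $(R,\zeta)$, equations (\ref{lim}) take the diagonal form
\begin{equation}
(-\partial_R+P_\pm\partial_\zeta)I_\pm=0,\qquad
I_\pm=w\mp c\chi+\frac{2c^2}{1\mp c}\ln R,\qquad
P_\pm=\frac{1\pm c}{2(1\mp c)}\,e^{-2\chi},
\label{diag}
\end{equation}
where
\begin{equation}
e^{-2\chi}=R^{-4c^2/(1-c^2)}\,e^{(I_+-I_-)/c}.
\label{chi}
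\end{equation}
Conversely, (\ref{diag}) makes $d\tau=e^{w+\chi}d\zeta-\frac12e^{w-\chi}dR$ closed, and gives back (\ref{lim}).

The initial surface is $\zeta=\zeta_0(R)=\frac\ell4e^{2R/\ell}$. We solve in the triangle
\begin{equation}
\Delta=\{R_0\le R\le R_2,\ \zeta_0(R)\le\zeta\le\zeta_0(R_2)\}.
\end{equation}
Every backward characteristic in $\Delta$ ends on the initial surface, so $I_\pm$ are bounded. Put $j_\pm=\partial_\zeta I_\pm$. Along the initial surface
\begin{equation}
(P_\pm+\zeta_0')\,j_\pm=\frac{dI_\pm}{dR}=\pm\frac c\ell+O(1),
\end{equation}
so $j_+>0>j_-$ there for small $\ell$. From (\ref{diag}) and (\ref{chi}),
\begin{equation}
(-\partial_R+P_\pm\partial_\zeta)j_\pm=-\frac{P_\pm}{c}\,(j_+-j_-)\,j_\pm .
\end{equation}
As in Lax's classical argument \cite{Lax}, the signs persist and $|j_\pm|$ decrease along the characteristics. The limiting solution is therefore smooth in all of $\Delta$.

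Now follow the shell that starts at $R_b$. At any point on it, the backward $+$ characteristic ends at a radius at most $R_b$, and the backward $-$ characteristic ends at a radius at most $R_2$. By (\ref{chi}), $e^{-2\chi}\le Ce^{(R_b+R_2)/\ell}$ on the shell, where now $C$ is any constant independent of $\ell$. So for small $\ell$,
\begin{equation}
\zeta\le\tfrac\ell4e^{2R_b/\ell}+Ce^{(R_b+R_2)/\ell}<\zeta_0(R_2)
\end{equation}
along the shell. It therefore crosses the outgoing light ray $R=R_a$ transversally, at an interior point of $\Delta$.

All characteristics leave $\Delta$ transversally through its two future sides. By continuous dependence, the exact solution is smooth and close to the limiting one in this region of the $(\tau,R)$ plane when $H$ is large. Its outgoing light ray from $(0,R_a)$ then meets the shell at a radius close to $R_a$, and the causal past of the meeting point lies in $\Delta$. Since $DF=-pR^2U>0$, at that point
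\begin{equation}
F\ge F_0(R_b)>R,\qquad U<0,
\end{equation}
so the sphere is trapped. All these conditions are open, and (B) follows. By the Raychaudhuri equation the area of the light cone keeps decreasing afterwards, so it never reaches infinity. It encloses the whole future of the ball $R\le R_a$. Whatever happens at the center is therefore hidden in a black hole.

Some comments on differentiability are needed. In (A) the initial density is unchanged, and the new velocity is smooth at the center, but on one sphere it is only known to be $C^1$. The metric (\ref{metric}) is then $C^1$, equations (\ref{ein}) hold pointwise, and the curvature is continuous away from $O$, being algebraic in $\rho$, $p$ and $F/R^3$. The special solutions of \cite{GHJ} are smoother than this. If the iteration is stopped after finitely many steps, we get $C^\infty$ velocities, arbitrarily close to $U_0$ in $C^1$, for which the density at a visible event exceeds any prescribed value. Smallness in $C^1$ cannot be replaced by smallness in $C^3$, since by continuous dependence such changes leave the solution regular for a fixed time. The question of \cite{Yang} is thus answered affirmatively in $C^1$. In the stronger norms used there it is not settled by our argument.

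We have not shown that the singularities in (A) are stable, or that they are of strong curvature type, and the density may diverge very slowly. They are produced by the focusing of sound, so they bear on cosmic censorship for fluids and not for fundamental fields. Also, our matter is a perfect fluid and not a general type I field, and the proof of (B) uses the linear equation of state.

The visibility obtained in \cite{JG} is local. Here it can be made global, because the spacetime near $R=R_1$ is exactly the unperturbed one. Suppose that in the unperturbed spacetime the outgoing radial light rays from some neighborhood of the initial center reach null infinity. Take $\Omega$ inside this neighborhood, and join it to the part of the unperturbed spacetime with $R\ge R_1$ that extends up to the light ray from $(T(R_1),R_1)$. This is a solution with the new data, and the geodesic from $O$ continues through it to infinity. Hence every static star obeying (\ref{eos}) develops a globally naked singularity after a suitable, arbitrarily small $C^1$ change of its velocity.

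To summarize, the initial density does not determine the end state of collapse, even when the equation of state is fixed and the evolution is unique. For every equation of state satisfying (\ref{eos}) and every smooth density profile, the velocities that lead to a naked singularity are dense in $C^1$. For $p=k\rho$, an open set of smooth velocities takes the same profile to a black hole.

\end{document}
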